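# Weight elimination in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weight elimination for rank three unitary groups, in terms of the irreducible components of the Emerton–Gee stack. The prime $p$ may be $2$ and may be arbitrarily ramified, and the local Galois representations need not be generic or semisimple. For $p\ge5$, under Taylor–Wiles hypotheses, we also prove the converse outside an explicit family of weights. That family is empty when the residue fields above $p$ are $\mathbb F_p$.

## 1. Introduction

Let $p$ be a prime, $F$ an imaginary CM field, and $\bar r:G_F\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ an irreducible representation arising from a definite unitary group. The weight part of Serre's conjecture asks for the set $W(\bar r)$ of its modular weights, in terms of the restrictions of $\bar r$ at the places above $p$.

For $n=2$, weight elimination is due to Gee–Liu–Savitt [GLS14, GLS15] for $p>2$ and to Wang [Wan17] for $p=2$. Their theorem allows any ramification, needs no genericity, and detects extension classes.

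In higher rank, the results of [LLHL19, LLHLM22] require genericity. The explicit weight set of Bhatt–Gee–Kisin [BGK26] does not, but it concerns unramified fields and semisimple local representations. For $n=3$, the weights of generic wildly ramified representations of unramified fields are determined in [LLHLM24]. Bartlett–Le Hung–Levin [BLHL26] prove the Breuil–Mézard conjecture for $n=3$ in minimal weight. Following [GK14], this expresses $W(\bar r)$ through certain cycles, whose supports one then has to find.

The irreducible components $\mathcal C_b$ of the Emerton–Gee stack are indexed by Serre weights [EG23]. For a local representation $\bar\rho$, let $W^{\mathrm{geom}}(\bar\rho)$ consist of the weights $b$ with $\bar\rho\in\mathcal C_b$, together with their shifts in the sense of [GHS18]. For $n=2$ and $p>2$ this is the explicit set of Gee–Liu–Savitt [EG23, §8.6]. For $n=3$ we also define a set $W^{\mathrm{tw}}(\bar\rho)\supseteq W^{\mathrm{geom}}(\bar\rho)$ by allowing *twisted* shifts (Definition 3.2). The global sets are defined place by place.

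**Theorem 1.1** (Theorem 6.1). *Let $F$ be an imaginary CM field which is unramified over its maximal totally real subfield $F^+$ at every finite place, and split over $F^+$ at the places above $p$. Let $\bar r:G_F\to\mathrm{GL}_3(\overline{\mathbb F}_p)$ be irreducible and modular.*

1. *If $p=2$, then $W(\bar r)\subseteq W^{\mathrm{tw}}(\bar r)$. For any $p$, if $a\in W(\bar r)$ and $w\mid p$, then some Jordan–Hölder factor of the Weyl module of $a_w$ lies in $W^{\mathrm{tw}}(\bar r|_{G_{F_w}})$.*
2. *If $p\ge5$, $\zeta_p\notin F$ and $\bar r(G_{F(\zeta_p)})$ is adequate, then*
$$W^{\mathrm{geom}}(\bar r)\subseteq W(\bar r)\subseteq W^{\mathrm{tw}}(\bar r).$$

The two local sets can differ only when the residue field is not $\mathbb F_p$, and only on weights having two consecutive entries that differ by $p-1$ at *every* embedding. For all other weights, (2) is a necessary and sufficient condition for modularity.

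Section 2 attaches lattices to a crystalline representation. Their grading is the $\mu_p$-equivariance discovered in [BGK26] for unramified fields. The idea of modifying at one embedding at a time comes from [GLS15]. Section 3 defines the weight sets and states the main local theorem. Section 4 constructs a test representation on each component, and Section 5 uses it to prove the local theorem. Section 6 deduces the global result by the method of [GK14, EG14].

### 1.1. Notations

Let $K/\mathbb Q_p$ be finite, with ramification index $e$ and residue field $k$ of degree $f$. Fix a uniformizer $\pi$, with Eisenstein polynomial $E$ over $W(k)$. Put $\mathbb F=\overline{\mathbb F}_p$. Everything over $\mathbb F$, including power series, is understood to be defined over a finite subfield.

Number the embeddings $\sigma_i:k\to\mathbb F$ by $i\in\mathbb Z/f$ so that $\sigma_i^p=\sigma_{i-1}$, and let $\omega_i$ be the fundamental characters. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$.

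For $\lambda\in\mathbb Z^3$ put $\lambda^{jj'}=\lambda_j-\lambda_{j'}$, and call $\lambda^{12},\lambda^{23}$ the *gaps* of $\lambda$. We write $\le$ for the dominance order, and $\lambda\sim\mu$ for congruence modulo $p$ up to permutation. Put $\eta=(2,1,0)$. A crystalline representation has *type* $\mu=(\mu_i)$ if, for each $i$, its Hodge–Tate weights are $\mu_i$ at one embedding $\kappa_i$ above $\sigma_i$ and $\eta$ at the others. By twisting, we assume that all Hodge–Tate weights are nonnegative.

Let $C=\widehat{\overline K}$, let $u=(\pi^{1/p^m})_m\in C^\flat$, and let $G_\infty\subset G_K$ be the stabilizer of $u$. Normalize $v(u)=1$, and put $\epsilon(h)=h(u)/u$ for $h\in G_K$. Fix $g\in G_K$ moving $\pi^{1/p}$, and set
$$\xi=\epsilon(g)-1,\qquad c=v(\xi)=ep/(p-1).$$
Write $\mathbb F\otimes_{\mathbb F_p}\mathcal O_{C^\flat}=\prod_i R_i$. For a representation $V$ over $\mathbb F$, we extend $v$ to $V\otimes_{\mathbb F_p}C^\flat$ by taking the minimum over coordinates. The *residue* of an element of $R_i$ is its class modulo the elements of positive valuation.

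Let $D(V)=(V\otimes k((u))^{\mathrm{sep}})^{G_\infty}$. Given $\bar\rho$, we put $M=D(\bar\rho^\vee)=\prod M_i$, so that $\varphi:M_{i-1}\to M_i$. Each $M_i$ is $\mathbb Z/p$-graded by the subspaces $u^r\varphi(M_{i-1})$.

For $\mathbb F[[u]]$-lattices $P,P'$, let $\operatorname{pos}(P,P')$ be the dominant $\lambda$ such that $lu^\lambda$ is a basis of $P$ for some basis $l$ of $P'$. It satisfies the triangle inequality for $\le$. We write $\varphi^*P$ for the lattice spanned by $\varphi(P)$. A lattice $P\subset M_i$ is *stable* if $(g-1)P\subset\xi R_iP$. Stability is preserved by intersections and by multiplication by powers of $u$.

## 2. The main lemma

**Lemma 2.1.** *Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$. Let $\rho:G_K\to\mathrm{GL}_3(\mathcal O)$ be crystalline of type $\mu$, with all $\mu_i^{13}\le2p$, and let $\mathfrak M\subset M$ be the reduction of its Kisin module. There are lattices $L_i\subset M_i$ and endomorphisms $N_i$ of $\mathfrak M_i/u$ with the following properties.*

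1. *$\operatorname{pos}(\varphi^*\mathfrak M_{i-1},L_i)\le\mu_i$ and $\operatorname{pos}(L_i,\mathfrak M_i)\le(e-1)\eta$.*
2. *$L_i$ is graded, and $\operatorname{pos}(\varphi^*P,L_i)\sim\mu_i$ for every lattice $P\subset M_{i-1}$.*
3. *In a basis of $\mathfrak M_i$, each $h\in G_K$ has matrix $1+(\epsilon(h)-1)u^{1-e}N_i$ modulo $\xi u^{2-e}$.*
4. *$L_i$ is stable. If $m$ is a basis of $\mathfrak M_{i-1}$, the endomorphism with matrix $u^pN_{i-1}$ in the basis $\varphi(m)$ preserves $L_i$.*
5. *Suppose that $\mu_i=(p+s,r,0)$ with $0<r<s<p$. Then $\mathfrak M_{i-1}$ has colength one in $\varphi^{-1}(L_i)$. If moreover $\varphi(m)u^{-(p,s,r)}$ is a basis of $L_i$, then the $(3,1)$ entry of $N_{i-1}$ in the basis $m$ is zero.*

*Proof.* Let $\mathcal E$ be the prismatic $F$-crystal of $\rho^\vee$; its value on the Breuil–Kisin prism is the Kisin module [BS23]. Consider the prism
$$B=W(k)[[x,y]],\qquad \varphi(x)=x^p,\quad\varphi(y)=y^p,\qquad d=E(x+y),$$
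with $\pi\mapsto x+y$. Let $A$ be the matrix of Frobenius on the free $B\otimes\mathcal O$-module $\mathcal E(B)$. Setting $(x,y)=(u,0)$ recovers the Kisin module.

*The Galois action.* Let $B'$ be the prismatic envelope obtained by adjoining $x'$, with $\varphi(x')=x'^p$, and $z=(x'-x)/d$ [BS22, Prop. 3.13]. The crystal gives a matrix $U$ over $B'\otimes\mathcal O$ with
$$U\,A(x',y)=A(x,y)\,\varphi(U),\qquad U=1+zN^0+U'.$$
Here $N^0$ has entries in $B\otimes\mathcal O$, and $U'$ is a convergent combination of the nonconstant monomials in the $\delta^j(z)$ other than $z$. Let $N_i$ be the reduction of the $i$-th component of $N^0(0,0)$.

Map $B'$ to $A_{\inf}$ by $(x,x',y)\mapsto([u],h[u],0)$. Then $U$ becomes the matrix of $h$. The ideal $J=([\epsilon(g)^{1/p}]-1)$ is $\delta$-stable, and $z$ lands in $[u]J$. Since $\delta([u]t)=[u]^p\delta(t)$, the monomials in $U'$ land in $[u]^2J$. Modulo $p$, the element $z$ becomes $(\epsilon(h)-1)u^{1-e}$ and $J$ becomes $(\xi u^{-e})$. This proves (3).

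*A connection.* Let $S$ be the ring of power-bounded functions on the closed bidisc $|x|,|y|\le|\pi|$ over $W(k)[1/p]$. Then $d\in pS$ and $\varphi(d)\in pS^\times$. Hence the square-zero extension $B\oplus d^{-1}S\,\mathrm dx$, with $\varphi(\mathrm dx)=px^{p-1}\mathrm dx$, is a prism over $B$.

Map $B'$ to it by $x'\mapsto x+\mathrm dx$. Then $\delta^j(z)\mapsto x^{p^j-1}\mathrm dx/\varphi^j(d)$. So $U\mapsto1+N\,\mathrm dx$, where $d\cdot N$ has entries in $S\otimes\mathcal O$ and agrees with $N^0$ on $x=0$. Moreover
$$NA+\partial_xA=px^{p-1}A\,\varphi(N).\tag{2.1}$$

*The lattices.* Choosing $p$-power roots of the coordinates of any point of the divisor $x+y=\kappa(\pi)$ gives a map of prisms $B\to A_{\inf}$. Over $B_{\mathrm{dR}}^+$, the elementary divisors of $A$ are then given by the $\kappa$-labelled Hodge–Tate weights. This holds at every point. Hence, along this divisor, each ideal of minors of $A$ is generated by the corresponding power of $x+y-\kappa(\pi)$.

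Take the $i$-th component and set $y=\kappa_i(\pi)$. The inclusion $\varphi^*\mathcal E(B)\subset\mathcal E(B)$ becomes an inclusion $\mathfrak P\subset\mathfrak N$ of free $\mathcal O[[x]]$-modules, lifting $\varphi^*\mathfrak M_{i-1}\subset\mathfrak M_i$. Put $\mathfrak L=\mathfrak P[1/x]\cap\mathfrak N$. It is free because $\mathfrak N/\mathfrak L$ has no $x$-torsion. Let $L_i$ be its reduction.

The inclusion $\mathfrak P\subset\mathfrak L$ has position $\mu_i$ at $x=0$. The inclusion $\mathfrak L\subset\mathfrak N$ has position $\eta$ at the other $e-1$ zeros of $d$. Both are isomorphisms at all other height one primes. Reducing the resulting divisibilities of minors gives (1).

By (2.1), the $x$-adic completion of $\mathfrak L[1/p]$ is preserved by $x\partial_x+px^p\varphi(N)$, written in the basis of $\mathfrak P$. The matrix $\varphi(N)$ is a series in $x^p$, and
$$x^{-\mu_{i,3}}\mathfrak P\subset\mathfrak L\subset x^{-\mu_{i,1}}\mathfrak P$$
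with $\mathcal O$-flat quotients. As $\mu_i^{13}\le2p$, it follows that $\mathfrak L$ is preserved by
$$\nabla=x\partial_x+x^pN',\qquad N'=p\varphi(N)|_{x=0}.$$
The matrix $N'$ is integral and reduces to a nonzero scalar multiple of $N_{i-1}$.

The operator $\nabla$ respects the $\mathbb Z/p$-grading of $x^{-\mu_{i,1}}\mathfrak P/x^{-\mu_{i,3}}\mathfrak P$. Its eigenvalues in degree $r$ are integers congruent to $r$, so different degrees share no eigenvalue. Therefore $\mathfrak L$ is graded. The degrees occurring in $\mathfrak L/x$ are the entries of $-\mu_i$. Since two graded lattices have a common homogeneous adapted basis, (2) follows.

Being graded, $L_i$ is preserved by $u\partial_u$, hence by $u^pN_{i-1}$. By (3), the matrix of $g$ in the basis $\varphi(m)$ is $1+(\text{unit})\,\xi u^pN_{i-1}$ modulo $\xi u^{2p}$. On a homogeneous column of coordinates with lowest exponent $r$, the element $g$ acts by $\epsilon(g)^r$ modulo $\xi^pu^{r+p}$, hence modulo $\xi u^{r+2p}$. This proves (4).

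For (5), put $X=x^p$ and let $Q_j\subset\mathcal O((X))^3/\mathcal O[[X]]^3$ be the image of $\{w:x^jw\in\mathfrak L\}$. These submodules are saturated. After inverting $p$, both $Q_0$ and $Q_{p-s}$ are cyclic, of lengths $1$ and $2$ respectively. This gives the first assertion. It also gives a basis
$$q_1=X^{-1}y_1\in Q_0,\qquad q_2=X^{-1}y_2+tX^{-2}y_1\qquad(t\neq0)$$
of $Q_{p-s}$. Now
$$(pX\partial_X+XN'+p)\,q_2=t\,(X^{-1}N'y_1-pX^{-2}y_1).$$
By saturation, the expression in parentheses lies in $Q_{p-s}$. Under the last hypothesis of (5), $Q_0$ and $Q_{p-s}$ reduce to $X^{-1}\langle m_1\rangle$ and $X^{-1}\langle m_1,m_2\rangle$. Hence $N_{i-1}m_1\in\langle m_1,m_2\rangle$. ∎

## 3. Serre weights

A *Serre weight* is a tuple $a=(a_i)\in(\mathbb Z^3)^f$ with all gaps in $[0,p-1]$. It labels an irreducible representation $F_a$ of $\mathrm{GL}_3(k)$. We identify $a$ and $b$ when $F_a\cong F_b$, that is, when $a_i-b_i=(pn_{i-1}-n_i)(1,1,1)$ for some integers $n_i$. Let $W^{\mathrm{cris}}(\bar\rho)$ be the set of $a$ such that $\bar\rho$ has a crystalline lift of type $a+\eta$.

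**Definition 3.1.** For $\mu\in\mathbb Z^3$ put
$$\mu^-=(\mu_3+p,\ \mu_2,\ \mu_1-p),\qquad \mu^+=(\mu_2+p,\ \mu_1-p,\ \mu_3).$$
Call $\mu$ *upper* if $\mu^{12},\mu^{23}<p<\mu^{13}$. Write $b\uparrow a$ if, for each $i$, either $b_i=a_i$, or $a_i+\eta$ is upper and $b_i+\eta=(a_i+\eta)^-$.

The $F_b$ with $b\uparrow a$ are the Jordan–Hölder factors of the Weyl module of $a$ [Her09, Prop. 3.18]. If $\mu$ is upper, the simple module of highest weight $\mu-\eta$ also occurs in the Weyl module of $\mu^+-\eta$ [Jan03, II.7.18]. When $p=2$ nothing is upper.

**Definition 3.2.** Put $\varpi_1=(1,0,0)$ and $\varpi_2=(1,1,0)$, and let $a,b$ be Serre weights.

- We call $a$ a *shift* of $b$ if $a_i=b_i+(p-1)\sum_{j\in J}\varpi_j$ for all $i$, where $J\subseteq\{1,2\}$ is fixed and possibly empty.
- We call $a$ a *twisted shift* of $b$ if there is a nonconstant function $j:\mathbb Z/f\to\{1,2\}$ with $a_i=b_i+p\varpi_{j(i)}-\delta_i$ for all $i$. Here $\delta_i$ is the permutation of $\varpi_{j(i+1)}$ whose $j(i)$-th gap is $1$.

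If $a$ is a nontrivial shift or a twisted shift of some weight, then every $a_i$ has a gap equal to $p-1$.

Call $j\in\{1,2\}$ a *Steinberg index* of $b$ if the $j$-th gap of every $b_i$ is $p-1$. We say that $\bar\rho$ has *shape* $b$ if it is upper triangular, with diagonal characters $\chi_1,\chi_2,\chi_3$, and the following hold:

- $\chi_j|_{I_K}=\prod_i\omega_i^{b_{i,j}+e\eta_j}$;
- for each Steinberg index $j$, we have $\chi_j/\chi_{j+1}=\bar\varepsilon$ and the extension is très ramifiée;
- $\chi_j/\chi_{j'}\ne1,\bar\varepsilon$ whenever one of $j,\dots,j'-1$ is not a Steinberg index.

We use the following results of [EG23, Thms. 4.8.12, 4.8.14, 5.5.12, 6.5.1]. The reduced stack of three-dimensional mod $p$ representations of $G_K$ is equidimensional of dimension $3ef$. Its components $\mathcal C_b$ are indexed by Serre weights, and a dense open subset of $\mathcal C_b$ consists of representations of shape $b$. The representations admitting a potentially crystalline lift of a given regular Hodge type and inertial type form a union of components.

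If $b$ has at most one Steinberg index, then *every* representation of shape $b$ lies in $\mathcal C_b$. Indeed, the successive extensions are unobstructed, so these representations form one irreducible family, whose closure contains $\mathcal C_b$.

**Definition 3.3.** Let $W^{\mathrm{geom}}(\bar\rho)$ be the set of shifts of the weights $b$ with $\bar\rho\in\mathcal C_b$. Let $W^{\mathrm{tw}}(\bar\rho)$ be the set of their shifts and twisted shifts.

**Lemma 3.4.** *If $\bar\rho$ has shape $b$ and $a$ is a shift of $b$, then $\bar\rho$ has an ordinary crystalline lift of type $a+\eta$ compatible with its flag.*

*Proof.* The blocks joined by Steinberg indices have ordinary crystalline lifts [EG23, Lem. 5.5.4]. Twist them by crystalline characters with trivial reduction to obtain the required weights. The extensions between blocks lift because the relevant groups $H^2$ vanish. They are crystalline because, all relevant Hodge–Tate weights being positive, $H^1_f=H^1$. ∎

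Our main local result is the following.

**Theorem 3.5.** *Let $p$ and $K$ be arbitrary. Each component $\mathcal C_b$ contains a representation $\bar\rho$ with the following properties.*

1. *If $a\in W^{\mathrm{cris}}(\bar\rho)$, then $b\uparrow a$, or $a$ is a shift or a twisted shift of $b$.*
2. *Suppose that $b\uparrow a$ and $b_i\neq a_i$. Let $\nu$ be obtained from $a+\eta$ by replacing $a_i+\eta$ with $(a_i+\eta)^+$. Then $\bar\rho$ has no crystalline lift of type $\nu$.*

**Corollary 3.6.** *Let $\bar\rho:G_K\to\mathrm{GL}_3(\mathbb F)$ be arbitrary. If $a\in W^{\mathrm{cris}}(\bar\rho)$, then some $b\uparrow a$ lies in $W^{\mathrm{tw}}(\bar\rho)$. If $p=2$, then*
$$W^{\mathrm{geom}}(\bar\rho)\subseteq W^{\mathrm{cris}}(\bar\rho)\subseteq W^{\mathrm{tw}}(\bar\rho).$$

*Proof.* The crystalline loci are unions of components. Apply Theorem 3.5(1) and Lemma 3.4. ∎

## 4. A test representation on each component

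Fix $b$, and put $\beta_i=b_i+\eta$ and $\Lambda_i=\beta_i+p(e-1)\eta$. Given a basis $l_i$ of a stable lattice, we write $g(l_i)=l_i(1+\xi\Theta_i)$.

**Proposition 4.1.** *There are $\bar\rho\in\mathcal C_b$ and stable lattices $O_i\subset M_i$, with bases $l_i$, such that:*

1. *$\varphi(l_{i-1})u^{-\Lambda_i}$ is a basis of $O_i$;*
2. *if the image in $O_i/u$ of a stable sublattice is nonzero and proper, then it does not contain $l_{i,1}$ and is not contained in $\langle l_{i,1},l_{i,2}\rangle$;*
3. *if $\beta_{i+1}^{13}\le p$, then $v(\Theta_{i,31})\le e-1$.*

We look among the representations of shape $b$. Fix their diagonal characters. Choose bases of the $D(\chi_j^{-1})_i$ in which $\varphi$ is given by $t_{i,j}u^{\Lambda_{i,j}}$ with $t_{i,j}\in\mathbb F^\times$, and let $t_i=\operatorname{diag}(t_{i,j})$. Put $r_i=e-1$ if $\beta_{i+1}^{13}\le p$, and $r_i=e$ otherwise.

**Lemma 4.2.** *Let $\bar\rho$ have shape $b$, and apply Lemma 2.1 to an ordinary lift of type $\beta$. Then the $L_i$ have bases $l_i$, lifting the chosen bases of the graded pieces, with*
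$$\varphi(l_{i-1})=l_i\,n_i\,t_i\,u^{\Lambda_i},\qquad n_i=\begin{pmatrix}1&0&0\\x_i&1&0\\z_i&y_i&1\end{pmatrix}\in\mathrm{GL}_3(\mathbb F[[u]]).$$
*The matrix $\Theta_i$ is lower triangular, and $u^{r_i}\mid\Theta_{i,31}$. The residues of $\Theta_{i,21}$, $\Theta_{i,32}$ and $u^{1-e}\Theta_{i,31}$ are the corresponding entries of $N_i$.*

*Proof.* For two lattices, let $\operatorname{gr}(P,P')\in\mathbb Z^3$ list their relative positions on the graded pieces of the flag. This is additive, and $\operatorname{gr}\le\operatorname{pos}$.

The reduced Kisin module of the last diagonal character of the lift embeds in the last graded piece of $\mathfrak M$, with colengths $d_i\ge0$. The last entry of $\operatorname{gr}(\varphi^*\mathfrak M_{i-1},\mathfrak M_i)$ is therefore $\beta_{i,3}-pd_{i-1}+d_i$. It is at least $\beta_{i,3}$, so all $d_i$ vanish. The same argument for exterior powers gives
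$$\operatorname{gr}(\varphi^*\mathfrak M_{i-1},\mathfrak M_i)=\beta_i+(e-1)\eta.$$
Thus both inequalities of Lemma 2.1(1) are equalities, and in both $\operatorname{gr}=\operatorname{pos}$.

If $\operatorname{gr}(P,P')=\operatorname{pos}(P,P')=\lambda$, inspection of minors shows that $lu^\lambda$ is a basis of $P$ for every basis $l$ of $P'$ adapted to the flag. Apply this to a homogeneous adapted basis of $L_i$. We obtain a basis $m_{i-1}$ of $\mathfrak M_{i-1}$ such that $\varphi(m_{i-1})u^{-\beta_i}$ is a basis of $L_i$. After rescaling by units, take $l_i=m_iu^{(e-1)\eta}$.

The remaining assertions follow from Lemma 2.1(3). When $\beta^{13}_{i+1}>p$ we also use Lemma 2.1(4), which forces $N_{i,31}=0$. ∎

Next we recall a construction of extension classes (compare [BaSt22]). Let $\chi=\chi_j/\chi_{j'}$ with $j<j'$. The chosen bases give a generator $\mathfrak f_i$ of $D(\chi)_i$, of valuation $-s_i$, where
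$$s_i=\sum_{m\ge1}\Lambda^{jj'}_{i+m}\,p^{-m}.$$
If $j'=j+1$, then $c-1\le s_i\le c$, with $s_i=c$ exactly when $j$ is a Steinberg index.

An element $h$ acts on a monomial $\zeta=u^m\mathfrak f_i$ by $\epsilon(h)^{v(\zeta)}$. So $v((h-1)\zeta)\ge c+v(\zeta)$. The inequality is strict if $v(\zeta)\in p\mathbb Z_{(p)}$, and otherwise it is an equality for $h=g$.

Suppose that $\zeta\in D(\chi)$ has valuation at least $-c$. Then
$$w_h=-\sum_{m\ge0}\varphi^m\big((h-1)\zeta\big)\tag{4.1}$$
converges. It is the unique solution of $(\varphi-1)w_h=(h-1)\zeta$ of positive valuation. If $(\varphi-1)Y=\zeta$, then $h\mapsto w_h-(h-1)Y$ is a cocycle of $G_K$ with values in $\chi$. The module $D$ of the corresponding extension has a splitting in which the off-diagonal parts of $\varphi$ and $h$ are $\zeta$ and $w_h$.

For $j'=j+1$ and $x\in\mathbb F[[u]]^f$, let $[x]\in H^1(G_K,\chi)$ be the class obtained from $\zeta=(x_i\mathfrak f_i)$.

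We also need the relation between successive $\Theta_i$. Since $g$ and $\varphi$ commute,
$$(1+\xi\Theta_i)\,g(n_i)\,\epsilon(g)^{\Lambda_i}=n_i(1+\xi\Psi_i),\qquad \Psi_i=\xi^{p-1}t_iu^{\Lambda_i}\varphi(\Theta_{i-1})u^{-\Lambda_i}t_i^{-1}.$$
Let $q_i\in[0,p-1]$ be congruent to $-\beta_i^{13}$. The entries $\Psi_{i,21},\Psi_{i,32},\Psi_{i,31}$ have valuations at least $p-\beta_i^{12}$, $p-\beta_i^{23}$ and $q_i$ respectively. Writing $\partial=u\partial_u$, we obtain modulo $\xi$:
$$\begin{aligned}
\Theta_{i,jj}&\equiv-\beta_{i,j},\\
\Theta_{i,21}&\equiv\Psi_{i,21}-(\partial+\beta_i^{12})x_i,\\
\Theta_{i,32}&\equiv\Psi_{i,32}-(\partial+\beta_i^{23})y_i,\\
\Theta_{i,31}&\equiv\Psi_{i,31}+y_i\Psi_{i,21}-x_i\Psi_{i,32}+x_i(\partial+\beta_i^{23})y_i-(\partial+\beta_i^{13})z_i.
\end{aligned}\tag{4.2}$$
Let $\alpha_i,\alpha'_i\in\mathbb F$ be the residues of $\Theta_{i,21},\Theta_{i,32}$. The next lemma holds equally for the index $2$, with $y$ and $\alpha'$ in place of $x$ and $\alpha$.

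**Lemma 4.3.**

1. *If $1$ is a Steinberg index, then all $\alpha_i$ are nonzero.*
2. *Suppose that $1$ is not a Steinberg index, and that the corresponding subquotient of $\bar\rho^\vee$ has class $[x']$. Then in Lemma 4.2 we can arrange that $x=x'$. Each $\Theta_{i,21}$ is a linear function of $x$, and each $\alpha_i$ is a nonzero linear form in $x$.*

*Proof.* By (4.2), $\alpha_i=-\beta_i^{12}x_i(0)$ if $\beta_i^{12}\neq p$. If $\beta_i^{12}=p$, then $\alpha_i$ is a unit multiple of $\alpha_{i-1}$.

(1) If one $\alpha_i$ vanishes, they all do. By Lemma 2.1(3), the off-diagonal part of every $h$ then has positive valuation, so the extension class is $[x]$. Formula (4.1) works equally for the unramified deformation of $\chi$ over the dual numbers, so this class lifts to that deformation. Its cup product with the unramified class is therefore zero. Thus it is peu ramifiée, a contradiction.

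(2) The two extensions of $\varphi$-modules are isomorphic. So there are $d_i\in\mathbb F((u))$ with
$$x'_i-x_i=(t_{i,2}/t_{i,1})\,u^{-\Lambda_i^{12}}\varphi(d_{i-1})-d_i.$$
Considering the smallest $v(d_i)$ shows that all $d_i$ are integral. Then $v(d_{i-1})\ge\Lambda_i^{12}/p>e-1$. Replacing $l_{i,1}$ by $l_{i,1}+d_il_{i,2}$ therefore preserves the conclusions of Lemma 4.2, and gives $x=x'$.

As $s_i<c$, the off-diagonal part of $g$ has positive valuation. It is thus given by (4.1), which is linear in $x$. The last assertion follows from the first paragraph. ∎

*Proof of Proposition 4.1.* Take $O_i$ to be spanned by $l_i$, and let $\theta_i$ be the residue of $\Theta_{i,31}$. The image of a stable sublattice is invariant under the residue of $\Theta_i$. So (2) holds if the first basis vector and the third dual basis vector are cyclic for this residue. Computing the two determinants, we see that it suffices to have
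$$\alpha_i\alpha_i'\ne0,\qquad \alpha_i\alpha_i'+\beta_i^{23}\theta_i\neq0,\qquad\alpha_i\alpha_i'-\beta_i^{12}\theta_i\ne0.\tag{4.3}$$

If $b$ has a Steinberg index, then all $r_i=e$. Hence $\theta_i=0$ and (3) is vacuous, and Lemma 4.3 supplies the required point of $\mathcal C_b$.

Assume from now on that $b$ has no Steinberg index. Every pair $(x,y)$ then arises from some $\bar\rho$ of shape $b$. Only the indices $i$ with $r_i=e-1$ need attention. From now on $s_j$ refers to $\chi_1/\chi_3$, so that $s_j\ge2c-2$. Put $\tau_j=c+r_j-s_j$. Then
$$p\tau_{j-1}-\tau_j=q_j-r_j.\tag{4.4}$$

*Indices with $\tau_i\le0$.* We claim that $\tau_{j-1}\le0$ implies $q_j\le r_j$. Otherwise $\tau_j\le-1$ and $e\le p-1$. But some $r_i$ equals $e-1$, so (4.4) gives $\tau_j>-e/(p-1)\ge-1$, a contradiction.

Consequently, as $j$ runs through $i+1,i+2,\dots$, either $q_j=r_j$ always, or the first failure is an inequality $q_j<r_j$.

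Let $\gamma_j$ be the residue of $u^{-r_j}\Theta_{j,31}$. Choose an $\mathbb F$-linear map $[\,\cdot\,]_j$ on $R_j$ which kills $1,u,\dots,u^{q_j-1}$ and sends $u^{q_j}t$ to the residue of $t$. When $q_j\le r_j$ we have $q_j<c$, so we may apply this map to the last line of (4.2). The term in $z_j$ disappears, and we get
$$\phi_j(\gamma_{j-1})+Q_j=\begin{cases}\gamma_j&\text{if }q_j=r_j,\\0&\text{if }q_j<r_j,\end{cases}$$
$$Q_j=\big[\,y_j\Psi_{j,21}-x_j\Psi_{j,32}+x_j(\partial+\beta_j^{23})y_j\,\big]_j.$$
Here $\phi_j$ is an $\mathbb F$-linear bijection, and $Q_j$ is bilinear in $(x,y)$.

If the equalities $q_j=r_j$ stop, these relations express $\gamma_i$ as a bilinear function of $(x,y)$. If they never stop, going once around gives such an expression for $(1-\phi)\gamma_i$. Here we use $\gamma_i\in\mathbb F$, and $\phi$ is a fixed unit times $\prod_jt_{j,3}/t_{j,1}$. We choose the unramified part of $\chi_3$ so that $1-\phi$ is a unit.

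Evaluate this bilinear function at the pair with $x_{i+1}=1$, $y_{i+1}=u^{q_{i+1}}$ and all other components zero. Then $Q_{i+1}=-\beta_{i+1}^{12}\neq0$ and the other $Q_j$ vanish. Thus $\gamma_i$ is not identically zero.

If $e>1$, then $\theta_i=0$. If $e=1$, then $\theta_i=\gamma_i$, and we check that the last two expressions in (4.3) are not identically zero.

- Let $f>1$. If the gap occurring in the expression is $p$, the expression is $\alpha_i\alpha_i'$. Otherwise $\alpha_i\alpha'_i$ vanishes at the pair above, while $\gamma_i$ does not.
- Let $f=1$. Then $q_i=r_i=0$, and at that pair both expressions equal $(\beta_i^{23})^2\phi/(1-\phi)\ne0$.

As $\mathbb F$ is infinite, we can choose $(x,y)$ so that all $\alpha_j\alpha_j'$ are nonzero, and so that (3) and (4.3) hold whenever $\tau_i\le0$.

*Indices with $\tau_i>0$.* Here $\tau_i\le e+1-c<1$. Write $\tau_i=p^m\tau'$ with $\tau'$ a $p$-adic unit. By (4.4), there is a monomial $\zeta\in D(\chi_1/\chi_3)_{i-m}$ of valuation $\tau'-c$. Add a scalar multiple of its cocycle to the corner of $\bar\rho^\vee$. The result still has shape $b$, and only $z_{i-m}$ and the entries $\Theta_{j,31}$ change.

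By (4.1), the valuations of these changes are integers greater than $c-2>-1$. So (1) and stability are preserved. The $i$-th component of $w_g$ has valuation exactly $\tau_i$, since its terms have distinct positive valuations in $\tau_i+\mathbb Z$, one of which is $\tau_i$. Thus the change in $\Theta_{i,31}$ has valuation $e-1$.

For all but finitely many scalars, (3) and (4.3) now hold at $i$, and they continue to hold wherever they held before. We treat the indices with $\tau_i>0$ one after another. ∎

## 5. Proof of the local theorem

Let $\bar\rho$ and $O_i$ be as in Proposition 4.1. Suppose that $\bar\rho$ has a crystalline lift of type $\mu$, with all $\mu_i^{13}\le2p$. Let $L_i$ be its lattices from Lemma 2.1, and put
$$\Delta_i=\operatorname{pos}(L_i,O_i),\qquad\lambda_i=\operatorname{pos}(\varphi^*L_{i-1},L_i)-p(e-1)\eta.$$

**Lemma 5.1.** *We have $\operatorname{pos}(\varphi^*L_{i-1},O_i)=\Lambda_i+p\Delta_{i-1}$. Consequently*
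$$\beta_i+p\Delta_{i-1}-\Delta_i\le\lambda_i\le\mu_i,\qquad\lambda_i\sim\mu_i.\tag{5.1}$$

*Proof.* Write $\Delta=\Delta_{i-1}$. Choose $Y\in\mathrm{GL}_3(\mathbb F[[u]])$ such that $l_{i-1}Yu^\Delta$ is a basis of $L_{i-1}$. We need the elementary divisors of $u^{\Lambda_i}\varphi(Y)u^{p\Delta}$.

The image of $u^{-\Delta_3}L_{i-1}$ in $O_{i-1}/u$ is nonzero, so it is not contained in the span of the first two basis vectors. Hence the smallest exponent is $\Lambda_{i,3}+p\Delta_3$.

The image of $u^{1-\Delta_1}L_{i-1}\cap O_{i-1}$ is proper, so it does not contain the first basis vector. Looking at the inverse matrix, we find that the largest exponent is $\Lambda_{i,1}+p\Delta_1$. The determinant gives the middle one.

Now (5.1) follows from the triangle inequality and Lemma 2.1(1), (2). ∎

*Proof of Theorem 3.5.* (1) Let $\mu=a+\eta$. Let $\ell(\lambda)$ be either $\lambda_1-\bar\lambda$ or $\bar\lambda-\lambda_3$, where $\bar\lambda$ is the mean of the entries. The gaps of $\beta_i$ and $\mu_i$ lie in $[1,p]$, so (5.1) gives
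$$\ell(\Delta_i)-1\ge p\,(\ell(\Delta_{i-1})-1).$$
Hence $\ell(\Delta_i)\le1$ for all $i$ and for both choices of $\ell$.

Suppose that equality holds once. Then it holds for all $i$. All gaps of the $\Delta_i$ and $\beta_i$ are then $1$, and all gaps of the $\mu_i$ are $p$. So the inequalities in (5.1) are equalities, and $a$ is the shift of $b$ with $J=\{1,2\}$.

Otherwise each $\Delta_i$ is $0$, $\varpi_1$ or $\varpi_2$ modulo $(1,1,1)$. Up to scaling, $L_i$ then lies between $uO_i$ and $O_i$. By Lemma 5.1 and the monotonicity of elementary divisors,
$$\lambda_i=\beta_i+p\Delta_{i-1}-\delta_i$$
for some permutation $\delta_i$ of $\Delta_i$. In particular $\lambda_i$ is dominant.

A dominant $\lambda$ with $\lambda\le\mu_i$ and $\lambda\sim\mu_i$ is obtained from $\mu_i$ by adding multiples of $p$ with sum zero, staying within $[\mu_{i,3},\mu_{i,1}]$, and reordering. As the gaps of $\mu_i$ are at most $p$, the only possibilities are $\mu_i$ and, when $\mu_i^{13}>p$, also $\mu_i^-$. The gaps of $\mu_i^-$ are $p-\mu_i^{23}$ and $p-\mu_i^{12}$.

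If every $\Delta_i$ is a multiple of $(1,1,1)$, this says that $b\uparrow a$.

If instead $\Delta_{i-1}\equiv\varpi_j$ for some $i$, then the $j$-th gap of $\lambda_i$ is at least $1+p-1=p$. It must therefore equal $p$. Hence $\lambda_i=\mu_i$, and the $j$-th gap of $\delta_i$ is $1$. In particular $\Delta_i\not\equiv0$, so the same reasoning applies at every index. Thus $a$ is a shift or a twisted shift of $b$.

(2) Suppose that there is a lift of type $\mu=\nu$. After twisting, $\nu_i=(p+s,r,0)$ and $\beta_i=(p,s,r)$ with $0<r<s<p$.

For every $j$, the vectors $\beta_j$ and $\nu_j$ have the same sum, and $\beta_{j,3}-\nu_{j,3}\le p-2$. By (5.1), each $\Delta_j$ has sum zero, and the nonnegative integers $d_j=-\Delta_{j,3}$ satisfy $pd_{j-1}-d_j\le p-2$. So all $d_j$ vanish, and $L_j=O_j$ for all $j$.

Put $m=l_{i-1}u^{-(e-1)\eta}$, so that $\varphi(m)u^{-(p,s,r)}$ is a basis of $L_i$. By Lemma 2.1(1) and (5),
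$$\mathfrak M_{i-1}\subseteq\varphi^{-1}(L_i)\cap u^{-2(e-1)}L_{i-1}=\langle m_1,m_2,m_3\rangle.$$
Both sides have colength one in $\varphi^{-1}(L_i)=\langle u^{-1}m_1,m_2,m_3\rangle$, so $m$ is a basis of $\mathfrak M_{i-1}$. Lemma 2.1(5) now gives $N_{i-1,31}=0$. By Lemma 2.1(3), $v(\Theta_{i-1,31})\ge e$. This contradicts Proposition 4.1(3). ∎

## 6. Global results

Let $F$ and $\bar r$ be as in Theorem 1.1. In view of our sign convention, we say that $\bar r$ is *modular of weight* $a$ if $\bar r^\vee$ is so in the sense of [BLGG18, Def. 2.1.9]. We choose one place of $F$ above each place $v\mid p$ of $F^+$, and write $\bar r_v$ and $a_v$ for the corresponding components.

**Theorem 6.1.**

1. *If $a\in W(\bar r)$, then for each $v\mid p$ some $b\uparrow a_v$ lies in $W^{\mathrm{tw}}(\bar r_v)$. In particular $W(\bar r)\subseteq W^{\mathrm{tw}}(\bar r)$ when $p=2$.*
2. *If $p\ge5$, $\zeta_p\notin F$ and $\bar r(G_{F(\zeta_p)})$ is adequate, then $W^{\mathrm{geom}}(\bar r)\subseteq W(\bar r)\subseteq W^{\mathrm{tw}}(\bar r)$.*

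For (2) we use the following results, all with $p\ge5$.

**(A)** Three-dimensional potentially crystalline representations whose Hodge–Tate weights are $\eta$ at every embedding are potentially diagonalizable [BLHL26]. So are ordinary crystalline representations [BLGGT14, Lem. 1.4.3].

**(B)** Suppose that $\bar r$ is as in (2) and has an automorphic lift which is potentially diagonalizable above $p$. Choose local lifts at a finite set of split places containing the ramified places and those above $p$. Assume that the lifts above $p$ are regular and potentially diagonalizable. Then $\bar r$ has an automorphic lift, unramified elsewhere, which shares a component of the local deformation space with each chosen lift [BLGG13, Thm. A.4.1].

**(C)** A local representation with a regular potentially diagonalizable lift occurs, up to unramified twist, as every $\bar r'_v$ for some CM field and some modular $\bar r'$ as in (2) [EG14, Cor. A.7].

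**(D)** Fix a sufficiently small level. Taylor–Wiles patching ([Tho12], in the form of [GK14, §4] and [EG14, §5]) gives an exact functor $M_\infty$ on coefficient systems at $p$. Its values are finite modules over a power series ring $R_\infty$ over the completed tensor product of the local lifting rings. It has the following properties.

- $M_\infty(F_a)\ne0$ exactly when $\bar r$ is modular of weight $a$ at that level.
- On a lattice in a potentially crystalline locally algebraic type, $M_\infty$ is zero or maximal Cohen–Macaulay over the corresponding quotient of $R_\infty$.
- Every component of the support of $M_\infty(F_a)$ has the dimension of the special fibres of these quotients.

*Proof of Theorem 6.1.* (1) By [BLGG18, Thm. 2.1.2 and Lem. 2.1.11], which allow $p=2$, we have $a_v\in W^{\mathrm{cris}}(\bar r_v)$. Apply Corollary 3.6.

(2) Let $a\in W(\bar r)$, and choose a component of the support of $M_\infty(F_a)$. The local lifting rings are versal for the stacks of [EG23]. So by (D), this component determines at $v$ a branch of some $\mathcal C_b$ through $\bar r_v$. By exactness, $\mathcal C_b$ lies in the crystalline locus attached to every Weyl module containing $F_{a_v}$.

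By Theorem 3.5(1), either $a_v$ is a shift or twisted shift of $b$, or $b\uparrow a_v$ with $b\neq a_v$. Theorem 3.5(2) excludes the last case. This proves the second inclusion.

For the first inclusion, we note that the reductions of the types $\sigma(\tau)$ span the rational Grothendieck group of mod $p$ representations of $\mathrm{GL}_3(k)$. Indeed, let $T$ be an unramified maximal torus. Take a character of $T(\mathcal O_K/\pi^2)$ whose restriction to the congruence subgroup is given by a regular element of $\operatorname{Lie}T(k)$. Extend it to $T(\mathcal O_K)(1+\pi M_3(\mathcal O_K))$ and induce. The result is a type $\sigma(\tau)$ [BK99], and its reduction is induced from an arbitrary character of $T(k)$. Such inductions span the class functions on semisimple elements.

In particular $\bar r$ has a potentially crystalline automorphic lift with Hodge–Tate weights $\eta$. By (A), we may apply (B).

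Fix a level at which $\bar r$ is modular. By (A) and (B), every component of the quotient of $R_\infty$ attached to $\otimes_v\sigma(\tau_v)$ contains a point coming from an automorphic lift. This point is smooth on the generic fibre, by genericity of the local factors.

By multiplicity one [Lab11, Thms. 5.4, 5.9], the rank of $M_\infty$ at this point is the dimension of the invariants, under the level, of the factors away from $p$. That dimension depends only on the components away from $p$ [BLGGT14, Lem. 1.3.4]. Hence the cycle of $M_\infty(\otimes_v\overline{\sigma(\tau_v)})$ is the product of the special fibre cycles at the places $v\mid p$ with a nonzero cycle $Y$ independent of the $\tau_v$.

Write each local $F_a$ as a rational combination of the $\overline{\sigma(\tau)}$. Let $Z_a$ be the same combination of the special fibre cycles of the potentially crystalline stacks. By additivity, the cycle of $M_\infty(\otimes_vF_{a_v})$ is the product of $Y$ with the pullbacks of the $Z_{a_v}$. Thus $a\in W(\bar r)$ if and only if each $\bar r_v$ lies in the support of $Z_{a_v}$.

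It remains to show that $\mathcal C_b$ occurs in $Z_a$ whenever the local weight $a$ is a shift of $b$. Choose a point of $\mathcal C_b$ of shape $b$ lying on no other component. Using Lemma 3.4 and (C), globalize it to $\bar r'$. By (B) and [BLGG18, Lem. 2.1.11], $\bar r'$ is modular of some weight $a'$ with all $a'_v\uparrow a$. By the inclusion already proved, each $a'_v$ is a shift or twisted shift of $b$.

Suppose that $a'_v\neq a$. Then at some embedding neither weight has a gap equal to $p-1$. So both weights equal $b$, a contradiction. Hence $a'_v=a$ for all $v$. Applying the previous criterion to $\bar r'$ shows that $\mathcal C_b$ occurs in $Z_a$. ∎

**Remark 6.2.** Theorem 6.1 falls short of a complete determination of $W(\bar r)$ in two ways. First, we do not decide whether twisted shifts are modular. Second, for $p\le3$ we prove no converse, and for $p=3$ we do not separate an upper weight from the lower weight linked to it.
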